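\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\rk}{\mathrm{rk}}

\title{$L^2$-Betti numbers over a fixed virtually special group\\
are computable in deterministic polynomial time}
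\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix a finitely generated group $H$ that has a finite-index subgroup
embedding in a right-angled Artin group. Examples are Coxeter groups and
fundamental groups of finite-volume hyperbolic $3$-manifolds. We give a
deterministic polynomial-time algorithm that computes the exact von Neumann
rank of a matrix over $\Q[H]$, and hence the $L^2$-Betti numbers of the
$H$-covers of finite complexes. The same holds for their analogues modulo $p$.

This follows from a solution of Edmonds' problem for variables that commute
according to an arbitrary fixed graph. Arvind, Chatterjee and Mukhopadhyay
had solved the case of complete graphs over $\Q$. Our main step is a dimension
bound valid over every field: for a graph on $n$ vertices, a linear matrix of
rank $r$ attains normalized rank $r$ on matrices of size $(r+1)^n$.
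\end{abstract}

\section{Introduction}\label{sec:intro}

Let $X$ be a set of $m$ variables and let $M(N,\F)$ be the space of
$N\times N$ matrices over a field $\F$. A \emph{linear matrix} of size $N$ is
an expression
\[
T=B_0+\sum_{x\in X}B_x\,x,\qquad B_0,B_x\in M(N,\F).
\]
Edmonds' problem \cite{Edm} asks for the rank of $T$. Its difficulty depends
on which variables commute. If all of them do, a deterministic polynomial-time
algorithm would imply circuit lower bounds \cite{KI}. If none do, such
algorithms were found by Garg, Gurvits, Oliveira and Wigderson \cite{GGOW} and
by Ivanyos, Qiao and Subrahmanyam \cite{IQS2}. We study the commutation
patterns in between. The resulting rank has three descriptions.

\paragraph{Division rings:}
Let $\Gamma$ be a simple graph on $[n]=\{1,\dots,n\}$, and let
$X=X_1\sqcup\dots\sqcup X_n$ be a partition into nonempty parts. Throughout the
paper, $G$ denotes the \emph{right-angled Artin group}
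\[
G=\langle\, X \mid xy=yx \text{ for } x\in X_u,\ y\in X_v,\ uv\in E(\Gamma)\,\rangle .
\]
The group algebra $\F[G]$ has a universal division ring of fractions
$\cD_\F(G)$ \cite{JZ}. We write $\rk_G$ for rank over $\cD_\F(G)$, and $\rk$
for rank over a commutative field. For $n=1$, $\rk_G(T)$ is the non-commutative
rank. The \emph{partially commutative Edmonds problem} for $\Gamma$ is to
compute $\rk_G(T)$, given $X$ and $T$.

\paragraph{$L^2$-Betti numbers:}
Let $H$ be a group. A matrix $M$ over $\Q[H]$ defines a bounded operator between
finite sums of copies of $\ell^2(H)$. Its \emph{von Neumann rank}
$\rk^{(2)}_H(M)$ is the von Neumann dimension of the closure of the image; see
\cite{Lueck}. For $H=G$ it equals $\rk_G(M)$.

Let $Y$ be a finite simplicial complex with $c_i$ simplices of dimension $i$.
An $H$-cover $\widehat Y\to Y$ is specified by labelling the oriented edges
with words in the generators of $H$, so that the product around each triangle
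is trivial. The boundary maps $\partial_i$ of $\widehat Y$ are matrices over
$\Q[H]$, which can be read off from the labels. The $L^2$-Betti numbers are
\begin{equation}\label{eq:betti}
b_i^{(2)}(\widehat Y;H)=c_i-\rk^{(2)}_H(\partial_i)-\rk^{(2)}_H(\partial_{i+1}).
\end{equation}

We call a finitely generated group \emph{virtually special} if it has a
finite-index subgroup that embeds in a right-angled Artin group. This class
contains the finitely generated Coxeter groups \cite{HW}, the cubulated
hyperbolic groups, and the fundamental groups of finite-volume hyperbolic
$3$-manifolds \cite{Agol,Wise}. It is this class that makes general graphs
$\Gamma$ important.

\paragraph{Controlled blow-ups:}
The third description is finite-dimensional. For a tuple
$\bd=(d_1,\dots,d_n)$ of positive integers put $|\bd|=d_1\cdots d_n$. We call
the factors of $\F^{d_1}\otimes\dots\otimes\F^{d_n}$ \emph{registers}.

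\begin{definition}\label{def:blowup}
For $v\in[n]$ let $\cA_v(\bd)=C_1\otimes\dots\otimes C_n\le M(|\bd|,\F)$, where
\[
C_u=\begin{cases}
M(d_v,\F) & \text{if } u=v,\\
\text{the scalar matrices in } M(d_u,\F) & \text{if $u$ is adjacent to $v$},\\
\text{the diagonal matrices in } M(d_u,\F) & \text{otherwise}.
\end{cases}
\]
A \emph{$\bd$-point} over an extension field $\K$ of $\F$ is a tuple
$P=(P_x)_{x\in X}$ with $P_x\in\cA_v(\bd)\otimes\K$ for $x\in X_v$. Put
\[
T(P)=B_0\otimes I+\sum_{x\in X}B_x\otimes P_x,
\qquad
\rho_T(\bd)=\max_{\K,\,P}\ \frac{\rk(T(P))}{|\bd|}.
\]
\end{definition}

So a variable in $X_v$ acts on register $v$, in a way that may depend on the
contents of the registers not adjacent to $v$. If $uv$ is an edge, then
$\cA_u(\bd)$ and $\cA_v(\bd)$ commute, because they do so in every tensor
factor. The maximum is attained at the \emph{generic} $\bd$-point, whose
coordinates are independent commuting indeterminates. In particular,
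$\rho_T(\bd)$ does not change when $\F$ is extended. We shall prove that
$\max_\bd\rho_T(\bd)=\rk_G(T)$.

\subsection{Earlier algorithms}

For $n=1$, Definition~\ref{def:blowup} gives the usual blow-ups. The regularity
lemma of \cite{IQS1} says that $\rho_T(d)$ is an integer. Derksen and Makam
\cite{DM} deduced that $d$ linear in $N$ suffices to reach the non-commutative
rank. A second proof, by deleting rows and columns, appears in \cite{IQS2}.

For complete $\Gamma$, the group $G$ is a direct product of $n$ free groups, and
$\rk_G$ is the rank over the multipartite rational functions of Klep, Vinnikov
and Vol\v{c}i\v{c} \cite{KVV}. Arvind, Chatterjee and Mukhopadhyay \cite{ACM}
compute it over $\Q$ in deterministic polynomial time for fixed $n$. This is the
closest earlier result. Their substitutions give each part $X_v$ a tensor factor
of its own, so any two parts commute. They therefore do not apply to a graph
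such as the pentagon.

For other groups one can use L\"uck's approximation theorem \cite{Lueck}, which
expresses $\rk^{(2)}_H$ as a limit over finite quotients when $H$ is residually
finite. L\"oh and Uschold \cite{LU} prove computability results for $L^2$-Betti
numbers. The general error estimates decay only logarithmically, and they give
no polynomial time bound. To our knowledge no polynomial-time algorithm, even a
randomized one, was known for a general fixed right-angled Artin group or closed
hyperbolic $3$-manifold group.

\subsection{Arbitrary graphs and virtually special groups}

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a graph on $n$ vertices.
\begin{enumerate}
\item[(1)] Let $T$ be a linear matrix over any field, and let $r=\rk_G(T)$. For
every $\bd$, the number $\rho_T(\bd)$ is an integer not exceeding $r$. It equals
$r$ whenever $d_v\ge r+1$ for all $v$.
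\item[(2)] Fix $\Gamma$ and a characteristic. Given $N$ and $X$, a deterministic
algorithm constructs, in time polynomial in $N$ and $m$, a tuple $\bd^*$ and a
$\bd^*$-point $P$ such that
\[
\rk_G(T)=\left\lceil \rk(T(P))/|\bd^*|\right\rceil
\]
for \emph{every} linear matrix $T$ of size $N$ over \emph{every} field of that
characteristic. The entries of $P$ lie in $\Q$, or in a finite field of
polynomial size.
\end{enumerate}
In particular, for each fixed $\Gamma$, the partially commutative Edmonds
problem over $\Q$ or a fixed finite field is in deterministic polynomial time.
\end{theorem}

In (2), $T(P)$ is formed over a common extension of the two fields. The theorem
goes beyond \cite{ACM} in allowing every graph and every characteristic, and in
using one substitution for all inputs of a given size.

\paragraph{Virtually special groups.}
Fix a virtually special group $H$, a finite generating set, and a subgroup $H_0$
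of finite index $q$ with an embedding in some $G$. A matrix $M$ over $\F[H]$ is
given by writing out each entry as a linear combination of words. Since $\F[H]$
is free of rank $q$ over $\F[H_0]$, restriction of scalars turns $M$ into a
matrix $M_0$ over $\F[H_0]\subseteq\F[G]$. For $\F=\Q$ we have
$\rk_H^{(2)}(M)=\rk_G(M_0)/q$; see Fact~\ref{fact:vn}. For $\F=\F_p$ we take
this formula as the definition. Then \eqref{eq:betti} defines mod $p$
$L^2$-Betti numbers; see \cite{AOS} for their relation to homology growth.

\begin{corollary}\label{cor:special}
Let $H$ be a fixed virtually special group, and let $\F$ be $\Q$ or a fixed
$\F_p$.
\begin{enumerate}
\item[(1)] Given a matrix $M$ over $\F[H]$, the rational number $\rk^{(2)}_H(M)$
can be computed in deterministic polynomial time.
\item[(2)] So can the $L^2$-Betti numbers over $\F$ of a given $H$-cover of a
given finite simplicial complex.
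\item[(3)] For every $M$ over $\Q[H]$ there is a unitary representation $\pi$ of
$H$, of dimension polynomial in the input length of $M$, with
$\rk(\pi(M))=\dim\pi\cdot\rk^{(2)}_H(M)$.
\end{enumerate}
\end{corollary}

\begin{remark}
\begin{enumerate}
\item[(a)] The running time in Theorem~\ref{thm:main}(2) is
$(N+m)^{2^{O(n)}}$. The exponent in the corollary therefore depends on $H$. We
make no claim for groups given as part of the input.
\item[(b)] Some restriction on the group is to be expected. A polynomial-time
algorithm with $\Gamma$ as input would solve the commutative Edmonds problem. So
would an extension of Corollary~\ref{cor:special}(1) to a single solvable
subgroup of $\mathrm{GL}(2,\Q)$, the Baumslag--Solitar group $BS(1,2)$.
\end{enumerate}
\end{remark}

\paragraph{Techniques.}
Models with one register per vertex or per non-edge have been used for graph
products in the study of soficity \cite{CHR} and of random matrices
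\cite{CC,MT}. Those results concern limits, while we need the exact rank in small
dimension.

We first show that the algebras $\cA_1(\bd),\dots,\cA_n(\bd)$ are spanned by
their intersections with one common division algebra. This extends the
regularity lemma of \cite{IQS1,IQS2} to controlled blow-ups. Next, explicit
unipotent actions of $G$ show that some blow-up, of uncontrolled size, attains
$\rk_G(T)$. Deleting a basis vector of a register takes controlled matrices to
controlled matrices, so it preserves all the commutation relations. This allows
us to shrink the blow-up by the deletion argument of \cite{IQS2}. Finally we
replace the indeterminates by explicit matrices, one register at a time.

\paragraph{Organization.}
Section~\ref{sec:prep} collects the results we quote.
Section~\ref{sec:subst} constructs the explicit matrices, and
Section~\ref{sec:reg} proves the regularity lemma. Theorem~\ref{thm:main} and
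Corollary~\ref{cor:special} are proved in Section~\ref{sec:main}.
Section~\ref{sec:hard} justifies part (b) of the remark.

\section{Preparations on ranks over group algebras}\label{sec:prep}

\paragraph{The universal division ring.}
Right-angled Artin groups are residually torsion-free nilpotent; this also
follows from Lemma~\ref{lem:faithful} below. Torsion-free nilpotent groups are
locally indicable and amenable, and their group algebras are Ore domains. So the
following is a special case of Jaikin-Zapirain's theorems on Hughes-free division
rings.

\begin{fact}[\cite{JZ}]\label{fact:jz}
Let $\F$ be any field and let $M$ be a matrix over $\F[G]$.
\begin{enumerate}
\item[(1)] For every homomorphism from $\F[G]$ to a division ring, the image of
$M$ has rank at most $\rk_G(M)$.
\item[(2)] Let $K_1\ge K_2\ge\cdots$ be normal subgroups of $G$ with trivial
intersection and torsion-free nilpotent quotients. Then the rank of $M$ over the
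Ore division ring of $\F[G/K_c]$ tends to $\rk_G(M)$ as $c\to\infty$.
\end{enumerate}
\end{fact}

\paragraph{Finite quotients.}
For a finite group $Q$ and a matrix $M$ over $\F[Q]$, let $\rk_Q(M)$ be the rank
of $M$ in the regular representation, divided by $|Q|$. We use the following
case of a theorem of Linnell, L\"uck and Schick.

\begin{fact}[\cite{LLS}]\label{fact:lls}
Let $\F$ be any field, $U$ a finitely generated torsion-free nilpotent group, and
$U_1\ge U_2\ge\cdots$ normal subgroups of finite index with trivial intersection.
For every matrix $M$ over $\F[U]$, the numbers $\rk_{U/U_i}(M)$ tend to the rank
of $M$ over the Ore division ring of $\F[U]$.
\end{fact}

\paragraph{The von Neumann rank.}
The first statement below holds for all locally indicable groups \cite{JL}. The
other two are the induction and restriction formulas in
\cite[Chapter~6]{Lueck}.

\begin{fact}\label{fact:vn}
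On matrices over $\Q[G]$ we have $\rk_G^{(2)}=\rk_G$. The von Neumann rank of a
matrix over $\Q[H]$ is unchanged if $H$ is replaced by a group containing it.
Restriction of scalars to a subgroup of finite index $q$ multiplies the von
Neumann rank by $q$.
\end{fact}

\paragraph{From words to linear matrices.}
We use a version of Higman's linearization that also removes inverses.

\begin{lemma}\label{lem:linear}
Let $M$ be a matrix over $\F[G]$, written with words of total length $\ell$. In
polynomial time one can construct a linear matrix $T$ such that
$\rk_G(T)=\rk_G(M)+\ell$. Moreover $\rk(T(P))=\rk(M(P))+\ell|\bd|$ for every
$\bd$-point $P$ consisting of invertible matrices.
\end{lemma}

\begin{proof}
Pad $M$ with zeros to make it square, and view its rows as linear forms in
unknowns $\xi_j$. Consider a term $c\,h_k\cdots h_1\xi_j$ with $k\ge1$ and
$h_i\in X\cup X^{-1}$. Put $\eta_0=\xi_j$ and introduce new unknowns
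$\eta_1,\dots,\eta_k$. For each $i$ add the row $\eta_i-x\eta_{i-1}$ if $h_i=x$,
and the row $x\eta_i-\eta_{i-1}$ if $h_i=x^{-1}$. Replace the term by $c\eta_k$.

Doing this for all terms gives a linear matrix $T$. The new rows and columns meet
in an $\ell\times\ell$ triangular block with diagonal entries in $X\cup\{1\}$.
This block is invertible over $\F[G]$, and its Schur complement is $M$.
\end{proof}

\section{Efficient construction of a rank-preserving substitution}\label{sec:subst}

The graph plays no role in this section. We construct matrices that nearly
preserve the commutative rank of every linear matrix of a given size. It is
essential that the coefficients may lie in any extension field.

The ideas here are known. Subspace designs were used to build lossless dimension
expanders by Guruswami, Resch and Xing \cite{GRX}, and to derandomize blow-ups by
Chatterjee, Ghosh, Gurjar, Raj and Thierauf \cite{CGGRT}. See \cite{OAI} for
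hitting sets for rational formulas over $\Q$. We give a full proof of the form we
need.

For integers $k,s\ge1$ put
\[
\lambda=2k(s+1),\qquad t=(\lambda+1)(k+1)s,\qquad E=\lambda t,\qquad J=k(\lambda+2).
\]
Let $\gamma\in\F^*$ have multiplicative order at least $Jt$. Over $\Q$ we take
$\gamma=2$.

\begin{proposition}\label{prop:subst}
Given $k$, $s$ and $\gamma$, one can construct $Y_1,\dots,Y_k\in M(e,\F)$, with
$1\le e\le E=O(k^3s^3)$, having the following property. Let $\K$ be an extension
of $\F$, let $A_0,\dots,A_k\in M(s,\K)$, and let $r$ be the rank of
$A_0+\sum_iA_iz_i$ over $\K(z_1,\dots,z_k)$. Then
\[
\rk\Big(A_0\otimes I+\sum_{i=1}^kA_i\otimes Y_i\Big)\ge e(r-1).
\]
The construction takes a number of field operations polynomial in $k$ and $s$,
and polynomial time over $\Q$.
\end{proposition}

Let $\cP$ be the space of polynomials in $z$ of degree less than $E$. For
$0\le j<J$, let $\cP_j$ be the subspace of those vanishing at $\gamma^{jt+b}$ for
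all $0\le b<t$. We use the same letters after extending scalars to $\K$. The next
lemma is the subspace design of Guruswami and Kopparty.

\begin{lemma}[\cite{GK}]\label{lem:design}
If $S\le\cP$ has dimension $\sigma$ over $\K$, with $1\le\sigma\le t$, then
\[
(t-\sigma+1)\sum_{j<J}\dim(S\cap\cP_j)\le\sigma(E-1).
\]
\end{lemma}

\begin{proof}
Take a basis $f_1,\dots,f_\sigma$ of monic polynomials of distinct degrees, and
form the matrix $(f_a(\gamma^bz))$ with $0\le b<\sigma$. Its determinant has
degree at most $\sigma(E-1)$. It is nonzero, since its top coefficient is a
Vandermonde determinant in the distinct elements $\gamma^{\deg f_a}$. At each
point $z=\gamma^{jt+b}$ with $0\le b\le t-\sigma$, the matrix has corank at least
$\dim(S\cap\cP_j)$, so the determinant vanishes to at least that order. These
points are all distinct.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:subst}]
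For $\sigma\le(k+1)s$ we have
$(J-k)(t-\sigma+1)\ge k(\lambda+1)\cdot\lambda(k+1)s=kE$. So
Lemma~\ref{lem:design} gives, for any $S$ with $1\le\dim S\le(k+1)s$,
\begin{equation}\label{eq:design}
\dim(S\cap\cP_j)\ge u\text{ for at least $J-k$ values of $j$}
\quad\Longrightarrow\quad \dim S>ku.
\end{equation}
For $w=(w_0,\dots,w_k)\in\cP^{k+1}$ put $\ell_j(w)=\sum_i\gamma^{ij}w_i$. Define
\[
\cV=\{w\in\cP^{k+1}:\ \ell_j(w)\in\cP_j\text{ for all }j<J\},\qquad e=\dim\cV.
\]
Counting equations gives $e\ge(k+1)E-Jt=E-2kt=2kst$. Let $H_i:\cV\to\cP$ be the
map $w\mapsto w_i$.

\emph{Step 1: the components of a nonzero $w\in\cV$ are linearly independent.}
The expression $\ell_j(w)$ is a nonzero vector-valued polynomial of degree at
most $k$, evaluated at $\gamma^j$. So it vanishes for at most $k$ values of $j$.
Apply \eqref{eq:design} with $u=1$ to the span of $w_0,\dots,w_k$. It follows
that $H_0$ and all the $\ell_j$ are injective on $\cV$. In particular $e\le E$.

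\emph{Step 2: small subspaces satisfy few relations.}
Let $W\le\cV$ have dimension $u$, with $1\le u\le s$, and put $S=\sum_iH_iW$.
Each $S\cap\cP_j$ contains $\ell_j(W)$, which has dimension $u$. By
\eqref{eq:design}, $\dim S>ku$. Hence
\[
R(W)=\Big\{(w^{(0)},\dots,w^{(k)})\in W^{k+1}:\ \sum_iH_iw^{(i)}=0\Big\}
\]
has dimension less than $u$.

\emph{Step 3: $\sum_{i=0}^kA_i\otimes H_i$ has rank at least $re$.}
Choose $r$ independent columns of $A_0+\sum_iA_iz_i$, and let $A_i'$ be the
corresponding $s\times r$ submatrices. For each $U\le\K^r$ we have
$\dim\sum_iA_i'U\ge\dim U$. Indeed, over $\K(z_1,\dots,z_k)$ the matrix
$A_0'+\sum_iA_i'z_i$ maps $U$ injectively into this sum.

Suppose that $\sum_iA_i'\otimes H_i$ kills a nonzero tensor. Write the tensor as
$\sum_{a=1}^u\xi_a\otimes\eta_a$, where the $\xi_a$ form a basis of some
$U\le\K^r$ and the $\eta_a$ form a basis of some $W\le\cV$. Then
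$1\le u\le r\le s$. The linear map
\[
(\K^s)^*\to W^{k+1},\qquad
\theta\mapsto\Big(\sum_a\theta(A_i'\xi_a)\,\eta_a\Big)_{i=0,\dots,k}
\]
takes values in $R(W)$. Its kernel is the annihilator of $\sum_iA_i'U$, so its
rank is at least $u$. This contradicts Step~2.

\emph{Step 4: square matrices.}
Choose $\pi:\cP\to\cV$ over $\F$ with $\pi H_0=I$, and put $Y_i=\pi H_i$. The
kernel of $\pi$ has dimension $E-e\le2kt$. So multiplying
$\sum_iA_i\otimes H_i$ by $I_s\otimes\pi$ lowers its rank by at most
$2kst\le e$. This proves the inequality.

A basis of $\cV$ and the map $\pi$ are obtained by solving linear systems of
polynomial size. Over $\Q$ their coefficients have polynomial bit length.
\end{proof}

\section{The regularity lemma for controlled blow-ups}\label{sec:reg}

\begin{lemma}[Regularity]\label{lem:reg}
For every linear matrix $T$ and every $\bd$, the number $\rho_T(\bd)$ is an
integer, and $\rho_T(\bd)\le\rk_G(T)$.
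\end{lemma}

As in \cite{IQS1}, integrality comes from a division algebra. Here it must be
compatible with all $n$ algebras $\cA_v(\bd)$ at once.

\begin{lemma}\label{lem:division}
There are a field $\LL\supseteq\F$, an infinite subfield $Z$ with
$\F\subseteq Z\subseteq\LL$, and a division $Z$-subalgebra
$D\subseteq M(|\bd|,\LL)$ containing $I$, with the following property. For every
$v$, the intersection $D_v=D\cap(\cA_v(\bd)\otimes\LL)$ spans
$\cA_v(\bd)\otimes\LL$ over $\LL$.
\end{lemma}

\begin{proof}
Index the coordinates by the group $\Omega=\prod_v\Z/d_v\Z$. Take independent
indeterminates $a_{v,i}$ and $y_v$, for $v\in[n]$ and $i\in\Z/d_v\Z$. Put
$\K=\F(a_{v,i})$ and $\LL=\K(y_1,\dots,y_n)$. The group $\Omega$ acts on $\K$ by
$\sigma^\omega(a_{v,i})=a_{v,i+\omega_v}$. The field $\K$ has finite degree over
the fixed field $\K^\Omega$.

For $f\in\K$ let $\Delta(f)$ be the diagonal matrix with entry
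$\sigma^\omega(f)$ at $\omega$. Let $\epsilon_v$ be the $v$th unit vector of
$\Omega$, and let $S_v$ be the cyclic shift of register $v$, given by
$(S_v\xi)(\omega)=\xi(\omega+\epsilon_v)$. Then
$S_v\Delta(f)=\Delta(\sigma^{\epsilon_v}f)S_v$. Hence the finite sums
\[
\sum_{\alpha\in\N^n}\Delta(f_\alpha)\,(y_1S_1)^{\alpha_1}\cdots(y_nS_n)^{\alpha_n},
\qquad f_\alpha\in\K,
\]
form a ring $R$. View a nonzero element of $R$ as a polynomial in the $y_v$. Its
lexicographically leading coefficient is an invertible matrix, so $R$ has no zero
divisors.

The ring $R$ contains $Z_0=\K^\Omega[y_1^{d_1},\dots,y_n^{d_n}]$ as scalar
matrices, and it is a finitely generated $Z_0$-module. Let $Z$ be the fraction
field of $Z_0$, and let $D$ be the $Z$-span of $R$. Then $D$ is a
finite-dimensional $Z$-algebra without zero divisors, hence a division algebra.

Fix $v$. Since $D_v$ is a ring, its $\LL$-span is an algebra. Suppose that $u=v$
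or that $u$ is not adjacent to $v$. Then $D_v$ contains $\Delta(a_{u,0})$, which
acts on register $u$ alone, as a diagonal matrix with distinct entries. Its
powers span all the diagonal matrices on that register. The ring $D_v$ also
contains $y_vS_v$. The cyclic shift and the diagonal matrices generate the full
matrix algebra on register $v$. So the span of $D_v$ is all of
$\cA_v(\bd)\otimes\LL$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:reg}]
For each $v$ choose an $\LL$-basis of $\cA_v(\bd)\otimes\LL$ inside $D_v$, and use
these bases as coordinates for $\bd$-points. Some minor of $T(P)$ of order
$\rho_T(\bd)|\bd|$ is a nonzero polynomial in the coordinates. As $Z$ is
infinite, this minor is nonzero at a point $P$ whose coordinates are all nonzero
elements of $Z$.

Every $P_x$ is then a nonzero element of $D$, and these elements satisfy the
defining relations of $G$. So $P$ defines a homomorphism $\F[G]\to D$. Let $r'$
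be the rank of $T(P)$ as a matrix over $D$. By Fact~\ref{fact:jz}(1),
$r'\le\rk_G(T)$. Row and column operations over $D$ bring $T(P)$ to diagonal form
with $r'$ identity blocks and zeros elsewhere. Its rank over $\LL$ is therefore
$r'|\bd|$, and $\rho_T(\bd)=r'$.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

We show that some large blow-up attains the rank, then reduce its size, and then
remove the indeterminates.

\subsection{Large blow-ups attain the rank}

Say that two variables \emph{conflict} if they are distinct and do not lie in
adjacent parts. A \emph{walk} is a finite sequence of variables, possibly empty,
in which consecutive terms conflict. For $c\ge1$ let $\Lambda_c$ be the free
abelian group with basis $b_w$, where $w$ ranges over the walks with at most $c$
terms. For $x\in X$ define
\[
E_xb_w=\begin{cases}
b_{xw}&\text{if $xw$ is a walk with at most $c$ terms},\\
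0&\text{otherwise}.
\end{cases}
\]
If $x$ and $y$ do not conflict, then $E_xE_y=0$. Hence $x\mapsto I+E_x$ defines
an action of $G$ on $\Lambda_c$, in which $x^k$ acts as $I+kE_x$ for all
$k\in\Z$. Let $K_c$ be the kernel of this action. The quotient $G/K_c$ is a group
of unitriangular integer matrices, so it is torsion-free nilpotent. Also
$K_{c+1}\le K_c$, because $\Lambda_c$ is a quotient module of $\Lambda_{c+1}$.
This construction is a variant of the Magnus embedding; compare \cite{DK}.

\begin{lemma}\label{lem:faithful}
$\bigcap_cK_c=1$.
\end{lemma}

\begin{proof}
Let $g\ne1$, and write $g=x_1^{k_1}\cdots x_l^{k_l}$ with $l$ minimal. All $k_i$
are nonzero. If $i<j$ and $x_i=x_j$, then some variable between them conflicts
with $x_i$, since otherwise the two factors could be merged.

Call $i_1<\dots<i_a$ a \emph{chain} if $x_{i_1}\cdots x_{i_a}$ is a walk. For
$c\ge l$,
\[
g\,b_\emptyset=\sum_{\text{chains}}k_{i_1}\cdots k_{i_a}\,b_{x_{i_1}\cdots x_{i_a}}.
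\]
Let $h(i)$ be the greatest length of a chain ending at $i$. By the first
paragraph, distinct indices carrying the same variable have distinct values of
$h$. In a chain of maximum length, the $j$th index $i_j$ has $h(i_j)=j$, or else
there would be a longer chain. A chain of maximum length is therefore the only
chain with its walk. That walk is nonempty and has a nonzero coefficient in
$g\,b_\emptyset$. So $g\notin K_c$.
\end{proof}

\begin{lemma}\label{lem:large}
For every linear matrix $T$ there are tuples $\bd$, with $\min_vd_v$ arbitrarily
large, such that $\rho_T(\bd)=\rk_G(T)$.
\end{lemma}

\begin{proof}
Put $r=\rk_G(T)$. By Lemma~\ref{lem:faithful} and Fact~\ref{fact:jz}(2), there is
a $c$ for which $T$ has rank $r$ over the Ore division ring of $\F[G/K_c]$. Apply
Fact~\ref{fact:lls} to the kernels of reduction modulo powers of $2$. We obtain
$a\ge1$ such that the image $Q$ of $G$ in
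$\mathrm{Aut}(\Lambda_c/2^a\Lambda_c)$ satisfies
\[
\rk_Q(T)>r-1.
\]

Let $\Omega$ be the set of vectors in $\Lambda_c/2^a\Lambda_c$ whose coordinate
at the empty walk is $1$. It is invariant under $Q$. It generates the module, so
$Q$ acts faithfully on it. Write $\Omega=\Omega_1\times\dots\times\Omega_n$,
where $\Omega_v$ records the coordinates at the walks that begin with a variable
in $X_v$. Each $\Omega_v$ has at least two elements.

A variable $x\in X_v$ adds the coordinate at $w$ to the coordinate at $xw$. It
changes only the component in $\Omega_v$. Each walk $w$ that it reads is empty or
begins with a variable conflicting with $x$. So it reads no component $\Omega_u$
with $u$ adjacent to $v$. Its permutation matrix therefore lies in
$\cA_v(|\Omega_1|,\dots,|\Omega_n|)$.

The same is true of the diagonal action on $\Omega^h=\prod_v\Omega_v^h$, for any
$h\ge1$. That action is thus a $\bd$-point with $d_v=|\Omega_v|^h$. A nonidentity
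element of $Q$ fixes at most a fraction $(1-1/|\Omega|)^h$ of $\Omega^h$. Hence
the proportion of points in free orbits tends to $1$ as $h\to\infty$. Each free
orbit contributes a copy of the regular representation of $Q$. For all large $h$
we get $\rho_T(\bd)>r-1$, and Lemma~\ref{lem:reg} gives $\rho_T(\bd)=r$.
\end{proof}

\subsection{Reducing the blow-up}

We now apply the deletion argument of \cite{IQS2} to a single register.

\begin{lemma}\label{lem:delete}
Let $T$ be a linear matrix of size $r$ with $\rho_T(\bd)=r$. Suppose that
$d_v\ge r+2$, and obtain $\bd'$ from $\bd$ by lowering $d_v$ by one. Then
$\rho_T(\bd')=r$.
\end{lemma}

\begin{proof}
Choose a $\bd$-point $P$ with $T(P)$ invertible. In each $P_x$ delete the rows
and columns in which register $v$ has its last value. A principal submatrix of a
scalar or diagonal matrix is again scalar or diagonal, so the result is a
$\bd'$-point $P'$.

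The matrix $T(P')$ arises from the invertible matrix $T(P)$ by deleting
$r|\bd|/d_v$ rows and as many columns. Its corank is therefore at most
\[
\frac{r|\bd|}{d_v}=\frac{r}{d_v-1}\,|\bd'|<|\bd'|.
\]
So $\rho_T(\bd')>r-1$, and Lemma~\ref{lem:reg} gives $\rho_T(\bd')=r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
The first assertion is Lemma~\ref{lem:reg}, which also settles the case $r=0$.
Let $r\ge1$, and suppose that $d_v\ge r+1$ for all $v$. Choose an $r\times r$
submatrix $T'$ of $T$ that is invertible over $\cD_\F(G)$. By
Lemma~\ref{lem:large}, $\rho_{T'}(\bd'')=r$ for some $\bd''$ that is
coordinatewise at least $\bd$. Repeated use of Lemma~\ref{lem:delete} gives
$\rho_{T'}(\bd)=r$. Finally $\rho_{T'}(\bd)\le\rho_T(\bd)\le r$.
\end{proof}

\subsection{The algorithm for the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Put $\bd=(N+1,\dots,N+1)$. Write the generic $\bd$-point in the standard
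$0$--$1$ bases of the algebras $\cA_v(\bd)$. Let $\mathbf z_v$ be the set of
coordinates of the matrices $P_x$ with $x\in X_v$. The sets $\mathbf z_v$ are
disjoint, and $k_v=|\mathbf z_v|\le m(N+1)^{n+1}$.

\emph{The construction.}
Set $\delta_0=|\bd|$. For $v=1,\dots,n$, apply Proposition~\ref{prop:subst} with
$k=k_v$ and $s=N\delta_{v-1}$. This gives one matrix of size $e_v$ for each
indeterminate in $\mathbf z_v$. Set $\delta_v=\delta_{v-1}e_v$.

Adjoin $n$ new tensor factors, of dimensions $e_1,\dots,e_n$. In the generic
point, replace each indeterminate in $\mathbf z_v$ by its matrix, acting on the
$v$th new factor. Call the resulting tuple $P$. Merge the $v$th new factor with
register $v$, for every $v$. A matrix $P_x$ with $x\in X_v$ acts as the identity
on all new factors other than the $v$th. So $P$ is a $\bd^*$-point, with
$d_v^*=(N+1)e_v$ and $|\bd^*|=\delta_n$.

\emph{Correctness.}
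Let $T$ have size $N$, and put $r=\rk_G(T)\le N$. Part (1) gives
$\rho_T(\bd)=r$ and $\rk(T(P))\le r\delta_n$. For the lower bound, let $\K$ be a
field containing the coefficients of $T$ and the field used in the construction.

Let $T_0$ be the value of $T$ at the generic $\bd$-point. Let $T_v$ be the matrix
obtained after substituting for $\mathbf z_1,\dots,\mathbf z_v$. It has size
$N\delta_v$, and its entries are affine in the remaining indeterminates. Let
$r_v$ be its rank over $\K(\mathbf z_{v+1},\dots,\mathbf z_n)$. Thus
$r_0=r\delta_0$ and $r_n=\rk(T(P))$.

Regard $T_{v-1}$ as a linear matrix in $\mathbf z_v$ with coefficients in
$\K(\mathbf z_{v+1},\dots,\mathbf z_n)$. Proposition~\ref{prop:subst} gives
$r_v\ge e_v(r_{v-1}-1)$. Dividing by $\delta_v$ and summing over $v$,
\[
\frac{r_n}{\delta_n}\ \ge\ r-\sum_{v=1}^n\frac1{\delta_{v-1}}\ \ge\ r-\frac n{2^n}\ >\ r-1.
\]
Hence $r=\lceil r_n/\delta_n\rceil$.

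\emph{Running time.}
We have $\delta_v=O(k_v^3N^3\delta_{v-1}^4)$, so $\delta_n\le(N+m)^{2^{O(n)}}$.
The same recurrence gives, in advance, a polynomial upper bound $L$ on all the
numbers $Jt$ that occur. In characteristic zero we use $\gamma=2$, and all bit
lengths are polynomial. In characteristic $p$ we use the smallest extension of
$\F_p$ with more than $L$ elements, and a generator $\gamma$ of its
multiplicative group. That field has at most $pL$ elements, so both can be found
by exhaustive search.

Given $T$ over $\Q$ or a fixed finite field, one Gaussian elimination on $T(P)$
now yields $\rk_G(T)$.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:special}: virtually special groups}

Fix coset representatives for $H_0$ in $H$. Under restriction of scalars, each
generator of $H$ becomes a $q\times q$ monomial matrix with nonzero entries in
$H_0$. Write these finitely many entries as words in the generators of $G$. These
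words depend only on the fixed data, and they are built into the algorithm.

A word of length $l$ in $H$ then becomes a monomial matrix whose nonzero entries
are words of length $O(l)$. So $M_0$ can be written down in polynomial time.
Lemma~\ref{lem:linear} turns it into a linear matrix $T$, of polynomial size $N$,
with
\[
\rk_H^{(2)}(M)=\frac{\rk_G(M_0)}q=\frac{\rk_G(T)-\ell}q .
\]
Theorem~\ref{thm:main} now gives (1), and \eqref{eq:betti} gives (2).

For (3), take $\bd=(N+1,\dots,N+1)$. The algebra $\cA_v(\bd)\otimes\C$ is closed
under adjoints and is a direct sum of full matrix algebras. Its unitary elements
are therefore Zariski dense in it. By Theorem~\ref{thm:main}(1), some $\bd$-point
$P$ of unitary matrices has $\rk(T(P))=|\bd|\,\rk_G(T)$. By
Lemma~\ref{lem:linear}, $\rk(M_0(P))=|\bd|\,\rk_G(M_0)$.

Restrict the representation $P$ to $H_0$ and induce it to $H$. The result $\pi$
is unitary of dimension $q(N+1)^n$, and $\pi(M)$ is $M_0(P)$ in a suitable basis.
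\qed

\section{Why the group has to be restricted}\label{sec:hard}

\begin{proposition}
The commutative Edmonds problem over $\Q$ reduces in deterministic polynomial
time to each of the following problems.
\begin{enumerate}
\item[(1)] Computing $\rk_G(T)$, with $\Gamma$ as part of the input.
\item[(2)] Computing $\rk_H^{(2)}$ over $\Q[H]$, for any fixed finitely generated
group $H$ containing elements $a,b$ with $bab^{-1}=a^2$ and $a$ of infinite
order.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $T$ have size $N$ and commuting variables $x_1,\dots,x_m$. For (1), take the
complete graph with one variable in each part. Then $G=\Z^m$ and
$\cD_\Q(G)=\Q(x_1,\dots,x_m)$.

For (2), take the least $k$ with $2^k>N$. Replace $x_i$ by the word
$b^{k(i-1)}ab^{-k(i-1)}$, which has polynomial length and equals
$a^{2^{k(i-1)}}$. Every minor of $T$ has degree at most $N$ in each variable. So
its distinct monomials go to distinct powers of $a$, and the new matrix has the
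same rank over $\Q(a)$ as $T$ has over $\Q(x_1,\dots,x_m)$. By
Fact~\ref{fact:vn}, applied to $\langle a\rangle\cong\Z$, this is its von Neumann
rank over $H$.
\end{proof}

\end{document}
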